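\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Necessity of the Taylor sign condition]{Necessity of the Taylor sign condition, generic nonexistence and finite time breakdown for the incompressible free boundary Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
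We prove that the Taylor sign condition $a>0$ is necessary for local well-posedness of the free boundary incompressible Euler equations without surface tension. The domain, the dimension and the vorticity are arbitrary. Our results are: (i) Regularity: if a $C^{1,\alpha}$ solution exists, then near any point where $a<0$, smoothness of the initial surface and vorticity forces smoothness of the initial velocity; (ii) Nonexistence: on every smooth domain, a generic $C^\infty$ or $H^s$ velocity which violates the sign condition has no $C^{1,\alpha}$ solution on any time interval; (iii) Breakdown: the smooth data whose Taylor coefficient first vanishes transversally form an open set, and for generic data in this set the solution is smooth up to that time but has no $C^{2,\alpha}$ continuation; (iv) In three dimensions, each of Dirichlet's global ellipsoidal solutions has arbitrarily small smooth perturbations which break down in this way.
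\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns a drop of ideal fluid with no surface tension. At time $t$ the drop fills a bounded connected domain $\Omega_t\subset\R^d$, $d\ge 2$, with boundary $\Gamma_t$ and outer unit normal $n$. The domain is carried by the velocity $v$, and
\begin{equation}\label{euler}
\begin{cases}
D_tv=-\nabla p-ge_d,\qquad \nabla\cdot v=0&\text{in }\Omega_t,\\
p=0&\text{on }\Gamma_t,
\end{cases}
\end{equation}
where $D_t=\partial_t+v\cdot\nabla$. Passing to a freely falling frame removes gravity and leaves the pressure unchanged, so we take $g=0$. We write $\nabla v$ for the matrix $(\partial_jv^i)$ and $\omega=\nabla v-(\nabla v)^T$ for the vorticity. The pressure is recovered at each time from
\begin{equation}\label{pressure}
-\Delta p=\tr(\nabla v)^2\ \text{ in }\Omega_t,\qquad p=0\ \text{ on }\Gamma_t,
\end{equation}
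and the \emph{Taylor coefficient} is the function
\[
a:=-n\cdot\nabla p\qquad\text{on }\Gamma_t.
\]
To leading order, a short surface wave of height $\sigma$ obeys
\begin{equation}\label{model}
D_t^2\sigma+a|D|\sigma=0 .
\end{equation}
It oscillates where $a>0$. Where $a<0$, a wave of frequency $\lambda$ can grow like $\exp(t\sqrt{|a|\lambda})$; this is the Rayleigh--Taylor instability \cite{Taylor}. For this reason the Sobolev theory of \eqref{euler} is built on the following hypothesis.

\medskip
\textbf{Taylor sign condition.} $a>0$ everywhere on $\Gamma_0$.
\medskip

Under this condition, Ifrim, Pineau, Tataru and Taylor \cite{IPTT} proved Hadamard well-posedness in $H^s$ for all $s>\frac d2+1$, together with a sharp continuation criterion. They point out that the problem is generally expected to be ill-posed once $a$ takes negative values, but that no general proof is known. Our first aim is to prove this in a strong form: typically there is no solution at all. Our second aim is to determine what happens to a smooth solution when $a$ reaches zero in the course of the evolution.

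\subsection{The Cauchy problem: states and classes of solutions}
A \emph{state} is a pair $(v,\Gamma)$, where $\Gamma$ bounds a domain $\Omega$ and $v$ is a divergence free field on $\Omega$. We denote by $\bH^s$ the set of states with $v$ and $\Gamma$ of class $H^s$, with no sign imposed on $a$. The word \emph{smooth} means $C^\infty$ up to the boundary.

Near a given smooth state, we may write $\Gamma$ as a normal graph and pull $v$ back to the given domain by a Piola transform. This identifies a neighborhood of the state with an open subset of a Fr\'echet space. The smooth states thus form a Baire space, and \emph{generic} will mean outside a meager set.

A nonexistence theorem is stronger when the class of solutions is larger. We use the following classes.

\begin{definition}
Let $k\in\{1,2\}$, $0<\alpha<1$, and let $\Gamma_0$ be of class $C^{k,\alpha}$. A \emph{$C^{k,\alpha}$ solution} on $[0,T]$ is a solution of \eqref{euler}--\eqref{pressure} whose flow maps $X(t):\overline\Omega_0\to\overline\Omega_t$ are bijective and satisfy
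\[
\partial_tX\in L^\infty([0,T];C^{k,\alpha}(\overline\Omega_0)).
\]
Its \emph{size} is this norm plus the supremum in $t$ of the Lipschitz constant of $X(t)^{-1}$.
\end{definition}

By Sobolev embedding, every solution in $C([0,T];\bH^s)$ with $s>\frac d2+k$ is a $C^{k,\alpha}$ solution for some $\alpha$. In particular, the case $k=1$ covers the whole range of \cite{IPTT}.

\subsection{Historical comments}
The role of the sign of $a$ in the linearized problem was identified in \cite{Taylor,BHL}. For irrotational flows the sign condition holds automatically, and well-posedness in Sobolev spaces goes back to Wu \cite{Wu97,Wu99}. With vorticity it is a real restriction. Under it, the local theory was developed in \cite{CL,Lindblad,CS07,SZ,WZZZ,IPTT}, among other works.

In the opposite direction, Ebin \cite{Ebin} showed that continuous dependence fails at a rigidly rotating disc. Results of this type are also known for compressible two-fluid equilibria \cite{GuoTice} and for free boundary MHD \cite{HaoLuo}. Recently Hao \cite{Hao} treated a rotating steady state in $\R^2\times S^1$. Each of these works studies perturbations of a particular background.

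For two dimensional interfaces between irrotational fluids, Lebeau \cite{Lebeau}, Kamotski and Lebeau \cite{KL} and Wu \cite{Wu06} proved that solutions in the unstable regime are automatically regular. We borrow from them the idea of deducing nonexistence from a regularity theorem; see also M\'etivier \cite{Metivier} for first order systems. Their arguments use an equation posed on the interface alone. This reduction is not available for \eqref{euler} on a drop, where $a$ can be negative only because of the vorticity.

A change of sign during the evolution was exhibited by Su \cite{Su} for Gevrey water waves with point vortices. For the Muskat problem, solutions which enter the unstable regime and later lose smoothness were constructed in \cite{CCFG}. Transitions from hyperbolicity to ellipticity in first order systems are studied in \cite{LNT}. Other ways in which ideal fluid flows can break down include splash singularities \cite{CCFGG,CS14}, cavity collapse \cite{LuoYang} and interior vorticity blow-up \cite{ABC,Zheng}. The breakdown found here is of a different kind, since the surface stays embedded and no norm blows up.

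\subsection{An overview of the main results}

\subsubsection{Regularity}
Where $a<0$, equation \eqref{model} is of elliptic type in space and time. One should then be free to prescribe the initial surface or its velocity, but not both. Our first theorem confirms this for the full problem.

\begin{theorem}[Regularity]\label{t:reg}
Consider a $C^{1,\alpha}$ solution on $[0,T]$ and a point $x_0\in\Gamma_0$ with $a(0,x_0)<0$. If $\Gamma_0$ and $\omega(0)$ are smooth near $x_0$, then $v(0)$ is smooth near $x_0$. Moreover, for small $t$, the surface $\Gamma_t$ and the trace of $v(t)$ on it are smooth near $X(t,x_0)$.
\end{theorem}

Nothing is assumed about the sign of $a$ away from $x_0$. The theorem gives explicit data with no solution. Start from any smooth state with $a(x_0)<0$, and add to the velocity a harmonic gradient which is small in $C^k$, $k\ge2$, but is not smooth near $x_0$.

\subsubsection{Nonexistence}
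Our main result characterizes solvability up to a meager set. It applies to $C^\infty$ data as well as to Sobolev data.

\begin{theorem}[Necessity of the Taylor sign condition]\label{t:non}
Let $\Omega_0\subset\R^d$ be any smooth bounded connected domain. Let $\cV$ be the space of divergence free fields in $C^\infty(\overline\Omega_0)$, or in $H^s(\Omega_0)$ for some $s>\frac d2+1$. Let $\cV_+\subset\cV$ be the open set where the Taylor sign condition holds. Let $\cS\subset\cV$ be the set of data which have a $C^{1,\alpha}$ solution on $[0,T]$ for some $\alpha>0$ and $T>0$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\cS\setminus\cV_+$ is meager in $\cV$.
\item Every element of $\cV\setminus\cV_+$ is a limit of data outside $\cS$.
\end{enumerate}
\end{theorem}

By \cite{IPTT} we have $\cV_+\subset\cS$. Hence \emph{the interior of $\cS$ is exactly $\cV_+$}: all data near a given one have a solution if and only if that datum satisfies the Taylor sign condition. This includes the borderline case $\min a=0$. The word ``meager'' cannot be replaced by ``empty'', as a rigidly rotating disc shows.

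\subsubsection{Breakdown}
The continuation criterion of \cite{IPTT} requires a positive lower bound for $a$. To see whether its loss actually ends the evolution, we consider the following data.

\begin{definition}
We denote by $\cT$ the set of smooth states whose solution exists and is smooth on a closed interval $[0,T_*]$, $T_*>0$, and satisfies:
\begin{enumerate}[label=\alph*)]
\item $a>0$ for $t<T_*$;
\item at time $T_*$ the function $a$ has a zero, and $D_ta<0$ at each of its zeros.
\end{enumerate}
\end{definition}

\begin{theorem}[Breakdown]\label{t:break}
The set $\cT$ is open, and $T_*$ is continuous on it. For generic data in $\cT$, the solution has no extension to a $C^{2,\alpha}$ solution on $[0,T]$, for any $T>T_*$ and any $\alpha>0$.
\end{theorem}

These solutions satisfy every other hypothesis of the continuation criterion, so the lower bound for $a$ cannot be dropped from it. We do not treat zeros of $a$ at which $D_ta$ also vanishes, and we do not exclude continuations which are less regular than $C^{2,\alpha}$.

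Theorem \ref{t:break} applies arbitrarily close to the classical global solutions of \eqref{euler}. A \emph{Dirichlet ellipsoid} is a solution of the form $\Omega_t=M(t)B_1$, $v=\dot MM^{-1}x$, where $B_1$ is the unit ball and $M(t)$ is a nonconstant positive diagonal matrix with determinant one. These solutions exist for all time and have $a>0$; see \cite{Sideris,LiuPego}.

\begin{corollary}\label{c:ell}
The set $\cT$ is nonempty for every $d\ge3$. If $d=3$, the initial state of every Dirichlet ellipsoid is a $C^\infty$ limit of states whose solutions break down in finite time, in the sense of Theorem \ref{t:break}.
\end{corollary}

By contrast, the expanding affine motions of a compressible gas are globally stable \cite{HJ,ShkSid}.

\subsection{Outline of the paper}
All of our estimates are local, near one particle on the surface.

\subsubsection{The linearized equation}
In Sections \ref{s:charts} and \ref{s:lin} we apply a tangential Littlewood--Paley projection to the flow map. The result $\zeta$ solves the linearized equation up to smoother errors. We then show that a gain of regularity for $\partial_t\zeta$ and for the normal trace $\zeta\cdot n$ implies the same gain for the whole solution. This step uses paraproducts \cite{Bony}, a good unknown in the sense of Alinhac \cite{Alinhac}, and the Cauchy invariants, as in the Lagrangian well-posedness theory \cite{CS07,KTV}.

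\subsubsection{Regularity and nonexistence}
In Section \ref{s:reg} we test the linearized equation against $\zeta$. This produces the form $\int|\partial_t\zeta|^2-\int_\Gamma a(\zeta\cdot n)^2$, which is coercive when $a<0$. Theorem \ref{t:reg} follows by iteration, and Theorem \ref{t:non} by a category argument.

\subsubsection{Crossing the threshold}
When $a$ changes sign, regularity in the unstable region no longer forces regularity of the data. Indeed, for $a=-t$ the model \eqref{model} has Airy solutions which oscillate for $t<0$ and decay for $t>0$. Instead we use the quantity $\int\partial_t\zeta\cdot\partial_1\zeta$, the pseudomomentum of wave mechanics \cite{AM}. In Section \ref{s:cross} we show that it is almost conserved through the change of sign, and that it is small once $a<0$.\subsubsection{Breakdown}
A traveling wave packet has pseudomomentum too large for this. In Section \ref{s:break} we deduce that such packets cannot cross the threshold, which proves Theorem \ref{t:break}. Section \ref{s:affine} treats the ellipsoids.

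\section{Analysis in Lagrangian charts}\label{s:charts}

\subsection{The well-posedness theory}
We use the following results from \cite[Theorems 1.3, 1.4 and 1.7]{IPTT}.

\begin{theorem}[\cite{IPTT}]\label{t:iptt}
Let $s>\frac d2+1$.
\begin{enumerate}[label=(\roman*)]
\item Every state in $\bH^s$ with $a>0$ has a solution in $C([0,T];\bH^s)$. The time $T>0$ is locally uniform, and the solution depends continuously on the data.
\item Solutions with $a>0$ are unique among those for which $\Gamma_t$ is bounded in $C^{1,1/2}$ and $v$, $D_tp$ are bounded in $W^{1,\infty}$.
\item The solution in {\rm(i)} continues as long as $a$ has a positive lower bound, $\Gamma_t$ stays uniformly embedded and bounded in $C^{1,1/2}$, and $v$ stays bounded in $W^{1,\infty}$.
\end{enumerate}
\end{theorem}

In particular, smooth data with $a>0$ give smooth solutions. Suppose a smooth solution has $a>0$ on a compact time interval. Then all smooth states sufficiently close to its initial state in $\bH^s$ have smooth solutions on the same interval, depending continuously on the data in $\bH^s$. By time reversal, the same is true at the final time.

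\subsection{The Lagrangian equations}
Set
\[
F=\nabla X,\qquad A=F^{-T},\qquad q=p\circ X,\qquad \nabla_x=A\nabla .
\]
Since $\det F=1$, the entries of $A$ are polynomials in those of $F$. We have $\nabla_xv=F_tA^T$, and \eqref{euler}--\eqref{pressure} give
\begin{gather}
X_{tt}+A\nabla q=0,\qquad \det F=1,\qquad \tr(F_tA^T)=0,\label{lag}\\
-\dv(A^TA\nabla q)=\tr(F_tA^T)^2,\qquad q=0\text{ on the boundary}.\label{lagp}
\end{gather}
The first equation implies $\partial_t(F^TX_t)=\nabla(\frac12|X_t|^2-q)$. Taking the curl in the sense of distributions yields the Cauchy invariants
\begin{equation}\label{cauchy}
F^TF_t-F_t^TF=\omega_0,
\end{equation}
where $\omega_0$ is the pullback of the initial vorticity by $X(0)$.

\begin{lemma}\label{l:schauder}
For a $C^{k,\alpha}$ solution, $q\in L^\infty_tC^{k,\alpha}$ and $a$ is continuous. If $k=2$, then also $q_t\in L^\infty_tC^{2,\alpha}$ and $q_{tt}\in L^\infty_tC^{1,\alpha}$, so that $D_t^2a$ is bounded. The bounds depend only on $\alpha$, $T$, the size of the solution, and the $C^{k,\alpha}$ geometry of $\Omega_0$.
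\end{lemma}

\begin{proof}
The bound for $q$ is the Schauder estimate for \eqref{lagp}; see \cite[Theorems 6.6 and 8.33]{GT}. It shows that $X_{tt}$ is bounded, so by interpolation $X_t\in C_tC^1$. The coefficients and the source in \eqref{lagp} are therefore continuous in time. By compactness and uniqueness for \eqref{lagp}, we get $q\in C_tC^1$.

Let $k=2$. Then $F_{tt}\in L^\infty_tC^\alpha$, and differentiating \eqref{lagp} in time gives $q_t\in L^\infty_tC^{2,\alpha}$. Hence $F_{ttt}\in L^\infty_tC^\alpha$, and a second differentiation gives $q_{tt}\in L^\infty_tC^{1,\alpha}$. Finally, $a=-n\cdot A\nabla q$ and $n=An_0/|An_0|$, where $n_0$ is the initial normal.
\end{proof}

In particular, Theorem \ref{t:iptt}(ii) applies to $C^{2,\alpha}$ solutions for as long as $a>0$.

\subsection{Charts}
Write $y=(y',y_d)$ and $B_\rho^+=\{|y|<\rho,\ y_d>0\}$. A \emph{chart} is obtained by composing the flow map with a volume preserving $C^{k,\alpha}$ embedding of $B^+_\rho$ into $\Omega_0$ which sends $\{y_d=0\}$ into $\Gamma_0$. We denote the composition again by $X$. Equations \eqref{lag}--\eqref{cauchy} keep their form. We always require $T\le1$ and
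\begin{equation}\label{small}
\|F-I\|_{L^\infty}+T\|F_t\|_{L^\infty}\le\kappa\qquad\text{on }[0,T]\times B_\rho^+,
\end{equation}
where $\kappa>0$ is a small constant depending only on $d$.

Charts exist near every boundary point. After a rigid motion, $\Omega_0$ is locally $\{x_d>\phi(x')\}$ with $\phi(0)=0$ and $\nabla\phi(0)=0$. We take
\begin{equation}\label{chart}
X(0,y)=(y',y_d+\phi(y'))
\end{equation}
and choose $\rho$ and $T$ small.

A function with compact support in $\{|y|<\rho,\ y_d\ge0\}$ will also be viewed as a function on $\overline\Omega_t$. Then $dx=dy$, and $\partial_t$ corresponds to $D_t$. We write $\int_\Gamma$ for integration over $\Gamma_t$.

Set $\beta=\alpha$ for a $C^{1,\alpha}$ solution and $\beta=1$ for a $C^{2,\alpha}$ solution. Then $F$, $F_t$ and $\nabla q$ belong to $L^\infty_tC^\beta$, where the case $\beta=1$ is understood as the Lipschitz class.

\subsection{Function spaces and products}
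Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood--Paley projections in the variables $y'$. For a time interval $I$, set
\[
[f]_r=\sup_\lambda\lambda^r\|P_\lambda f\|_{L^2(I\times\R^d_+)}.
\]
We say that $f\in\cB^r(I)$ if $[\chi f]_r<\infty$ for every $\chi\in C_c^\infty(\{|y|<\rho\})$. For functions independent of time we write $\cB^r$; this space contains $H^r(B_\rho^+)$. If $f$ is bounded and $\nabla' f\in\cB^r(I)$, then $f\in\cB^{r+1}(I)$.

\begin{lemma}\label{l:para}
Let $r>0$. Then $\cB^r(I)\cap L^\infty$ is an algebra. Moreover,
\begin{equation}\label{para}
P_\lambda(fg)=fP_\lambda g+gP_\lambda f+R_\lambda(f,g)+R_\lambda(g,f),
\end{equation}
where the bilinear operator $R_\lambda$ acts only in $y'$ and satisfies
\[
\|R_\lambda(f,g)\|_{L^2(I\times\R^d_+)}\lesssim\lambda^{-r-\beta}\|f\|_{L^\infty_tC^\beta}[g]_r .
\]
\end{lemma}

\begin{proof}
Write $f_\mu=P_\mu f$ and $\Pi(f,g)=\sum_\mu(f_{<\mu}+\frac12f_\mu)g_\mu$, so that $fg=\Pi(f,g)+\Pi(g,f)$. Only the terms with $\mu\gtrsim\lambda$ contribute to $P_\lambda\Pi(f,g)$. This gives the algebra property.

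Set $R_\lambda(f,g)=P_\lambda\Pi(f,g)-fP_\lambda g$. For $\mu\gg\lambda$, only frequencies of $f$ comparable to $\mu$ contribute, and the corresponding term is $O(\mu^{-r-\beta})$. For $\mu\approx\lambda$, we use that $f_{<\mu}+\frac12f_\mu-f$ is $O(\lambda^{-\beta})$ in $L^\infty$ and that $\|[P_\lambda,f]\|_{L^2\to L^2}\lesssim\lambda^{-\beta}$.
\end{proof}

The implicit constants below depend only on the exponents, the cutoffs, the H\"older bounds in the chart and the constants in the hypotheses. In particular, they are uniform over any family of solutions for which these quantities are uniform.

\section{The linearized equation}\label{s:lin}

We measure the regularity of a solution on an interval $I=[0,T']$ by the property
\begin{equation}\tag{$\mathrm R_r$}
F,\ \nabla q\in\cB^r(I),\qquad F_t\in\cB^{r-\frac12}(I).
\end{equation}
It always holds for $r=\alpha$. In this section we assume that it holds for some $r\ge\alpha$. It follows that
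\[
A,\ X_{tt}\in\cB^r(I),\qquad X,\ q\in\cB^{r+1}(I),\qquad X_t\in\cB^{r+\frac12}(I).
\]
Since $F_t$ also lies in $\cB^\alpha(I)$, we may apply Lemma \ref{l:para} to it even when $r\le\frac12$.

The notation $O(\lambda^{-m})$ stands for a function whose norm in $L^2(I\times B_\rho^+)$ is $\lesssim\lambda^{-m}$. For boundary quantities, the norm is taken on $I\times\{y_d=0\}$. Unlabeled norms are these $L^2$ norms.

\subsection{An approximate derivation}
Fix $\chi,\tilde\chi\in C^\infty_c(\{|y|<\rho\})$ with $\tilde\chi=1$ near the support of $\chi$. For $\lambda\ge2$ define
\[
\delta f=\tilde\chi P_\lambda(\chi f).
\]
For bounded $f$, this differs from $P_\lambda(\chi f)$ by $O(\lambda^{-\infty})$. Thus $\|\nabla'\delta f\|\approx\lambda\|\delta f\|$ up to such errors, both in the interior and on the boundary.

The operator $\delta$ commutes with $\partial_t$. If $f\in\cB^m(I)$, then $\nabla\delta f-\delta\nabla f=O(\lambda^{-m})$. In particular,
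\begin{equation}\label{commute}
\begin{gathered}
\nabla\delta X=\delta F+O(\lambda^{-r-1}),\qquad \nabla\delta q=\delta\nabla q+O(\lambda^{-r-1}),\\
\nabla\delta X_t=\delta F_t+O(\lambda^{-r-\frac12}).
\end{gathered}
\end{equation}

Now apply \eqref{para} to $\chi f$ and $\tilde\chi g$. The commutator $[\chi,P_\lambda]$ gains one derivative, again by \eqref{para}. We obtain the Leibniz rule
\begin{equation}\label{leibniz}
\delta(fg)=f\delta g+g\delta f+O(\lambda^{-m-\beta}),\qquad f,g\in\cB^m(I)\cap L^\infty_tC^\beta,\quad m>0 .
\end{equation}

For the Cauchy invariants we need a variant which loses less on $F_t$. Let $f,g$ be entries of $F$. In the expansion of $\delta(fg_t)$, the term $R_\lambda(\tilde\chi g_t,\chi f)$ is $O(\lambda^{-r-\beta})$, and the commutator with $\chi$ is $O(\lambda^{-r-\frac12})$. For the remaining term we write
\[
R_\lambda(\chi f,\tilde\chi g_t)=\partial_tR_\lambda(\chi f,\tilde\chi g)-R_\lambda(\chi f_t,\tilde\chi g).
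\]
Setting
\[
\gamma_0=\tfrac12\min\{\beta,\tfrac12\},
\]
we arrive at
\begin{equation}\label{leibnizt}
\delta(fg_t)=f\delta g_t+g_t\delta f+\partial_tR'+R'',\qquad R',R''=O(\lambda^{-r-2\gamma_0}).
\end{equation}
If $F(0)\in\cB^r$, then $R'(0)$ obeys the same bound in $L^2(B_\rho^+)$.

\subsection{The good variables}
If $\beta=1$, let $G=\nabla_xp$. Otherwise, let $G$ be a spatial mollification of $\nabla_xp$ at scale $\lambda^{-1}$, taken after a H\"older extension. In both cases
\[
|G-\nabla_xp|\lesssim\lambda^{-\beta},\qquad|\nabla G|\lesssim\lambda^{1-\beta}.
\]
We define
\[
\zeta=\delta X,\qquad Q=\delta q-G\cdot\zeta,\qquad\sigma=\zeta\cdot n\ \text{ on }\Gamma_t.
\]
Property $(\mathrm R_r)$ and the trace inequality $\|f\|_{L^2(y_d=0)}^2\le2\|f\|\|\partial_df\|$ give
\begin{equation}\label{sizes}
\begin{gathered}
\zeta,\ Q=O(\lambda^{-r-1}),\qquad\zeta_t=O(\lambda^{-r-\frac12}),\qquad\nabla\zeta,\ \nabla Q=O(\lambda^{-r}),\\
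\zeta|_\Gamma=O(\lambda^{-r-\frac12}).
\end{gathered}
\end{equation}

\begin{lemma}[The linearized system]\label{l:lin}
We have
\begin{equation}\label{lin}
\begin{cases}
\zeta_{tt}+\nabla_xQ=O(\lambda^{-r-\beta})&\text{in }\Omega_t,\\
\dv_x\zeta=O(\lambda^{-r-\beta})&\text{in }\Omega_t,\\
Q=a\sigma+O(\lambda^{-r-\frac12-\beta})&\text{on }\Gamma_t.
\end{cases}
\end{equation}
If $\beta=1$, the last relation holds with no error.
\end{lemma}

\begin{proof}
Apply \eqref{leibniz} to $F^TA=I$ and to $\det F=1$. This gives
\begin{equation}\label{deltaA}
\delta A=-A(\delta F)^TA+O(\lambda^{-r-\beta}),\qquad\tr(A^T\delta F)=O(\lambda^{-r-\beta}).
\end{equation}
By \eqref{commute}, the second relation is the divergence equation. Next, apply $\delta$ to the first equation in \eqref{lag}. In components,
\[
\zeta^i_{tt}+\partial_{x_i}\delta q-\partial_{x_i}\zeta^j\,\partial_{x_j}p=O(\lambda^{-r-\beta}).
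\]
The last two terms on the left differ from $\partial_{x_i}Q$ by at most a multiple of $\lambda^{-\beta}|\nabla\zeta|+\lambda^{1-\beta}|\zeta|$, which is $O(\lambda^{-r-\beta})$. On the boundary we have $\delta q=0$ and $\nabla_xp=-an$, which gives the third relation.
\end{proof}

\subsection{Recovering the regularity}
The next proposition does not involve the sign of $a$.

\begin{proposition}\label{p:recover}
Assume $(\mathrm R_r)$ on $I$. Let $0<\gamma\le\gamma_0$ and suppose that $F(0),\omega_0\in\cB^{r+\gamma}$. If
\begin{equation}\label{gain}
\zeta_t=O(\lambda^{-r-\frac12-\gamma}),\qquad\sigma=O(\lambda^{-r-\frac12-\gamma})
\end{equation}
for every choice of cutoffs, then $(\mathrm R_{r+\gamma})$ holds on $I$.
\end{proposition}

\begin{proof}
\emph{Step 1: the deformation gradient.} Let $Z=F^T\delta F-(\delta F)^TF$. Applying \eqref{leibnizt} to \eqref{cauchy} gives
\[
\partial_tZ=2\big(F_t^T\delta F-(\delta F)^TF_t\big)+\delta\omega_0+\partial_tR'+R''.
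\]
We integrate from $t=0$ and use \eqref{small} and the hypothesis on the data. This yields $\|Z\|\le C_d\kappa\|\delta F\|+C\lambda^{-r-\gamma}$. By \eqref{small}, \eqref{commute} and \eqref{lin}, the flat curl and divergence of $\zeta$ therefore satisfy
\begin{equation}\label{divcurl}
\|\nabla\zeta-(\nabla\zeta)^T\|+\|\dv\zeta\|\le C_d\kappa\|\nabla\zeta\|+C\lambda^{-r-\gamma}.
\end{equation}
Integration by parts in the half space shows that
\[
\|\nabla\zeta\|^2=\tfrac12\|\nabla\zeta-(\nabla\zeta)^T\|^2+\|\dv\zeta\|^2+2\int_I\int_{y_d=0}\zeta^d\,\dv'\zeta' .
\]
By frequency localization, up to $O(\lambda^{-\infty})$ errors we have
\[
\|\nabla'\zeta\|_{L^2(y_d=0)}\le C_d\lambda\|\zeta\|_{L^2(y_d=0)},\qquad\lambda\|\zeta\|_{L^2(y_d=0)}^2\le C_d\|\nabla\zeta\|^2 .
\]
Also $|\zeta^d|\le|\sigma|+C_d\kappa|\zeta|$ on the boundary, because $|n+e_d|\le C_d\kappa$. Combining these bounds with \eqref{divcurl},
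\[
\|\nabla\zeta\|^2\le C_d\kappa\|\nabla\zeta\|^2+C\lambda^{\frac12}\|\sigma\|\|\nabla\zeta\|+C\lambda^{-2r-2\gamma}.
\]
For small $\kappa$, \eqref{gain} now gives $\nabla\zeta=O(\lambda^{-r-\gamma})$. Hence $F\in\cB^{r+\gamma}(I)$.

\emph{Step 2: the pressure.} By Step 1 and \eqref{leibniz},
\[
\delta(A^TA\nabla q)=A^TA\nabla\delta q+O(\lambda^{-r-\gamma}).
\]
The source in \eqref{lagp} lies in $\cB^{r-\frac12}(I)$, by Lemma \ref{l:para}. Commuting $\delta$ with the divergence costs $O(\lambda^{-r})$. Thus
\[
-\dv\big(A^TA\nabla\delta q+O(\lambda^{-r-\gamma})\big)=O(\lambda^{\frac12-r}).
\]
We test against $\delta q$, which vanishes on the boundary, and use $\|\delta q\|\lesssim\lambda^{-1}\|\nabla\delta q\|+\lambda^{-\infty}$. Since $\gamma\le\frac12$, this gives $\nabla\delta q=O(\lambda^{-r-\gamma})$.

\emph{Step 3: the velocity gradient.} By \eqref{gain} and \eqref{commute}, the first $d-1$ columns of $\delta F_t$ are $O(\lambda^{\frac12-r-\gamma})$. Applying \eqref{leibniz} to \eqref{cauchy} and to $\tr(F_tA^T)=0$ gives
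\[
F^T\delta F_t-(\delta F_t)^TF=O(\lambda^{\frac12-r-\gamma}),\qquad\tr(A^T\delta F_t)=O(\lambda^{\frac12-r-\gamma}).
\]
Since $F$ is close to the identity, these relations determine the last column of $\delta F_t$ from the others, with the same bound. Hence $F_t\in\cB^{r+\gamma-\frac12}(I)$.
\end{proof}

We also record how $(\mathrm R_r)$ controls the boundary at each fixed time. Let $f$ be $X$ or $X_t$. Then $\partial_df$ is bounded and $f_t\in\cB^r(I)$. So for all $t,t'\in I$,
\begin{equation}\label{trace}
\|\delta f(t)\|^2_{L^2(y_d=0)}\lesssim\|\delta f(t)\|_{L^2(B_\rho^+)}\lesssim\|\delta f(t')\|_{L^2(B_\rho^+)}+\lambda^{-r}.
\end{equation}

\section{Regularity and nonexistence}\label{s:reg}

\subsection{The virial estimate}

\begin{lemma}\label{l:virial}
Assume $(\mathrm R_r)$ on $I$. Let $\theta$ be a smooth function on $I$ which vanishes at the right endpoint. Suppose that either $\theta(0)=0$ or $X(0)$ is smooth. Then
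\begin{equation}\label{virial}
\left|\int_I\theta\left(\int|\zeta_t|^2\,dx-\int_\Gamma a\sigma^2\right)dt\right|\lesssim\lambda^{-2r-1-2\gamma_0}.
\end{equation}
\end{lemma}

\begin{proof}
Pair the first equation in \eqref{lin} with $\theta\zeta$. By the divergence theorem,
\[
\int\nabla_xQ\cdot\zeta\,dx=\int_\Gamma Q\sigma-\int Q\dv_x\zeta\,dx .
\]
By \eqref{sizes} and \eqref{lin}, it follows that
\[
\left|\int_I\theta\left(\int\zeta_{tt}\cdot\zeta\,dx+\int_\Gamma a\sigma^2\right)dt\right|\lesssim\lambda^{-2r-1-\beta}.
\]
Now integrate by parts in time. The term containing $\theta'$ is bounded by a multiple of $\|\zeta_t\|\|\zeta\|\lesssim\lambda^{-2r-\frac32}$. The term at $t=0$ either vanishes or is $O(\lambda^{-\infty})$, since $\zeta_t(0)$ is bounded and $\zeta(0)$ decays rapidly when $X(0)$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reg}]
Use the chart \eqref{chart} at $x_0$. Choose $\rho$ and $T$ so small that $X(0)$ and $\omega_0$ are smooth and $a\le-c<0$ throughout the chart.

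Suppose that $(\mathrm R_r)$ holds on $[0,T']$ for every $T'<T$. Given $T'$, apply Lemma \ref{l:virial} on a slightly longer interval, with $\theta\ge0$ and $\theta=1$ on $[0,T']$. Both terms in \eqref{virial} are nonnegative, so \eqref{gain} holds on $[0,T']$ with $\gamma=\gamma_0$. Proposition \ref{p:recover} then gives $(\mathrm R_{r+\gamma_0})$. Starting from $r=\alpha$, we obtain $(\mathrm R_r)$ for every $r$.

Averaging \eqref{trace} over $t'$ shows that the traces of $X(t)$ and $X_t(t)$ on $\{y_d=0\}$ are smooth for each $0\le t<T$. This is the second assertion.

At $t=0$ we have $\Delta v^i=\partial_j\omega_{ij}$. Near $x_0$, the right side, the boundary and the Dirichlet data are all smooth. By boundary regularity for the Laplacian, so is $v(0)$.
\end{proof}

\subsection{The category argument}

\begin{proof}[Proof of Theorem \ref{t:non}]
By \eqref{pressure}, $a$ depends continuously on $v_0\in C^1(\overline\Omega_0)$, in the uniform norm. So the set $\cV_-=\{v_0\in\cV:\min a<0\}$ is open.

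\emph{Step 1: the closure of $\cV_-$ is $\cV\setminus\cV_+$.} Suppose $a(x_0)=0$ for some $v_0$ and $x_0$. The value $a(x_0)$ is a quadratic form $\mathfrak a$ in the velocity. Let $w$ be a nonzero rigid rotation field. Then $\tr(\nabla w)^2<0$, so $\mathfrak a(w)<0$ by Hopf's lemma. We have
\[
\mathfrak a(v_0+\epsilon w)=2\epsilon\,\mathfrak a(v_0,w)+\epsilon^2\mathfrak a(w).
\]
This is negative for all nonzero $\epsilon$ of a suitable sign, which proves the claim. In particular, the set $\{\min a=0\}$ is nowhere dense.

\emph{Step 2: $\cS\cap\cV_-$ is meager.} For $N\ge2$, let $\cS_N$ be the set of data in $C^1(\overline\Omega_0)$ which have a $C^{1,1/N}$ solution on $[0,1/N]$ of size at most $N$. Then $\cS\subset\bigcup_N\cS_N$.

Each $\cS_N$ is closed in $C^1$. Indeed, along a convergent sequence of data, Lemma \ref{l:schauder} and the Arzel\`a--Ascoli theorem give a subsequence for which $X$ and $X_t$ converge in $C_tC^1$ and $\nabla q$ converges weakly. The limit solves \eqref{lag}--\eqref{lagp} and has size at most $N$.

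Suppose that $\cS_N\cap\cV_-$ has an interior point in $\cV$. Smooth fields are dense in $\cV$, so we may take this point $v_0$ to be smooth. There are then $k\ge2$ and $\epsilon>0$ such that every smooth divergence free field within $\epsilon$ of $v_0$ in $C^k$ belongs to $\cS_N$.

Pick $x_0$ with $a(x_0)<0$. Let $\Psi$ be a harmonic function whose boundary values are $C^{k+3}$ but are not smooth in any neighborhood of $x_0$. Then $\nabla\Psi$ is a $C^k$ limit of smooth harmonic gradients. After multiplying $\Psi$ by a small constant, closedness gives $v_0+\nabla\Psi\in\cS_N$.

This datum has smooth vorticity, and its Taylor coefficient is still negative at $x_0$. Theorem \ref{t:reg} implies that $\nabla\Psi$ is smooth near $x_0$, a contradiction. Hence each $\cS_N\cap\cV_-$ is nowhere dense.

Steps 1 and 2 give (i). By Baire's theorem, $\cV_-\setminus\cS$ is dense in $\cV_-$. Together with Step 1, this gives (ii).
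\end{proof}

\section{Energy estimates across the threshold}\label{s:cross}

In this section we consider a $C^{2,\alpha}$ solution in a chart, so that $\beta=1$ and $\gamma_0=\frac14$. Let $L$ be a bound for the operator norm of $\nabla_xv$. We replace the sign condition by the assumption that, for some $K\ge2L+1$ and $c_0>0$,
\begin{equation}\label{trans}
D_ta+L|a|-Ka\le-c_0\qquad\text{on }[0,T]\times\{y_d=0\}.
\end{equation}
This allows $a$ to decrease through zero.

\begin{proposition}\label{p:cross}
Assume \eqref{trans}. Let $r\ge1$, and suppose that
\begin{equation}\label{data}
F(0),\ \omega_0\in\cB^r,\qquad X_t(0)\in\cB^{r+\frac12}.
\end{equation}
\begin{enumerate}[label=\alph*)]
\item If $a\ge0$ at time $T$, then $(\mathrm R_r)$ holds on $[0,T]$, with bounds independent of $T$.
\item If $a\le-c_1<0$ on $[T_1,T]$ for some $T_1<T$, then $(\mathrm R_r)$ holds on $[0,T']$ for every $T'<T$, and
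\begin{equation}\label{obstruction}
\left|\int\zeta_t(0)\cdot\partial_1\zeta(0)\,dy\right|\lesssim\lambda^{-2r-\frac34}.
\end{equation}
\end{enumerate}
\end{proposition}

The hypothesis \eqref{data} alone bounds the left side of \eqref{obstruction} only by $\lambda^{-2r-\frac12}$. Thus \eqref{obstruction} is a constraint on the data.

\begin{proof}
\emph{Step 1: the energy identity.} Assume $(\mathrm R_m)$ on an interval $I$ for some $\alpha\le m<r$. Set
\[
w=\zeta_t-(\nabla_xv)\zeta,\qquad h=n\cdot(\nabla_xv)n .
\]
Apply \eqref{leibniz} to $\tr(F_tA^T)=0$, and use \eqref{commute} and \eqref{deltaA}. This gives
\[
\dv_xw=\dv_x\zeta_t-\tr(\nabla_xv\,\nabla_x\zeta)=O(\lambda^{-m-\frac12}).
\]
Since $D_t\nabla_xv$ is bounded, \eqref{lin} gives
\[
w_t+\nabla_xQ=-(\nabla_xv)w+O(\lambda^{-m-1}).
\]
On the boundary, $D_tn=-(\nabla_xv)^Tn+hn$. Therefore
\[
\sigma_t=w\cdot n+h\sigma,\qquad Q=a\sigma .
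\]
The surface measure evolves by $D_t(dS)=-h\,dS$. Consider the linearized energy of \cite[Section 2]{IPTT},
\[
E(t)=\int|w|^2\,dx+\int_\Gamma a\sigma^2 .
\]
When we differentiate it, the terms containing $a\sigma\,w\cdot n$ cancel. We are left with
\begin{equation}\label{energy}
E'=-2\int w\cdot(\nabla_xv)w\,dx+\int_\Gamma(D_ta+ha)\sigma^2+e,\qquad\|e\|_{L^1(I)}\lesssim\lambda^{-2m-\frac32}.
\end{equation}
Here $e$ consists of the integral of $2Q\dv_xw$ and the pairing of $w$ with the error in its equation. Both are estimated by \eqref{sizes}.

\emph{Step 2: propagation of regularity.} Following the multiplier method for equations of mixed type \cite{Morawetz}, we multiply \eqref{energy} by $e^{-Kt}$ and use \eqref{trans}. For $t\in I$ we obtain
\begin{equation}\label{morawetz}
e^{-Kt}E(t)+\int_0^te^{-Kt'}\left(\int|w|^2\,dx+c_0\int_\Gamma\sigma^2\right)dt'\le E(0)+C\lambda^{-2m-\frac32}.
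\end{equation}
By \eqref{data} and the trace inequality, $|E(0)|\lesssim\lambda^{-2r-1}$.

In case a), take $I=[0,T]$ and $t=T$. Then $E(T)\ge0$.

In case b), we assume $(\mathrm R_m)$ on every $[0,T']$ with $T'<T$. Given $T_1<T'<T''<T$, apply Lemma \ref{l:virial} with $\theta\ge0$ compactly supported in $(T_1,T)$ and equal to one on $[T',T'']$. This gives
\begin{equation}\label{top}
\int_{T'}^{T''}\left(\int|\zeta_t|^2\,dx+\int_\Gamma\sigma^2\right)dt\lesssim\lambda^{-2m-\frac32}.
\end{equation}
Hence we can choose $t\in[T',T'']$ with $|E(t)|\lesssim\lambda^{-2m-\frac32}$.

In both cases, \eqref{morawetz} bounds $w$ and $\sigma$ by $O(\lambda^{-m-\frac12-\gamma})$, where $\gamma=\min\{\frac14,r-m\}$. Since $\zeta_t-w=O(\lambda^{-m-1})$, Proposition \ref{p:recover} gives $(\mathrm R_{m+\gamma})$. After finitely many steps we reach $(\mathrm R_r)$.

\emph{Step 3: the pseudomomentum.} In case b), fix $T_1<T'<T''<T$ and work on $I=[0,T'']$, where $(\mathrm R_r)$ now holds. Let
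\[
J(t)=\int\zeta_t\cdot\partial_1\zeta\,dy .
\]
Since $\int\zeta_t\cdot\partial_1\zeta_t\,dy=0$, \eqref{lin} and \eqref{sizes} give
\[
J'=\int Q\,\dv_x\partial_1\zeta\,dy-\int_\Gamma a\sigma\,n\cdot\partial_1\zeta+e_1,\qquad\|e_1\|_{L^1(I)}\lesssim\lambda^{-2r-1}.
\]
The first integral equals
\[
-\int\partial_1Q\,\dv_x\zeta\,dy-\int Q\,\partial_1A_{ij}\,\partial_j\zeta^i\,dy .
\]
Its norm in $L^1(I)$ is $\lesssim\lambda^{-2r-1}$, by \eqref{sizes} and \eqref{lin}.

In the boundary integral we write
\[
\sigma\,n\cdot\partial_1\zeta=\tfrac12\partial_1(\sigma^2)-\sigma\,\partial_1n\cdot\zeta
\]
and integrate by parts. The functions $a$, $n$ and the density of $dS$ are Lipschitz in $y'$. So this term is bounded by a multiple of $\int_\Gamma|\zeta|^2$, whose norm in $L^1(I)$ is also $\lesssim\lambda^{-2r-1}$. Consequently,
\[
|J(t)-J(0)|\lesssim\lambda^{-2r-1},\qquad t\in I .
\]

Finally, \eqref{top} holds with $m=r$. Together with $\nabla\zeta=O(\lambda^{-r})$, it gives
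\[
\int_{T'}^{T''}|J|\,dt\lesssim\lambda^{-r-\frac34}\lambda^{-r}.
\]
The last two bounds imply \eqref{obstruction}.
\end{proof}

\section{Breakdown of smooth solutions}\label{s:break}

We prove Theorem \ref{t:break} in two parts.

\subsection{Stability of transversal vanishing}

\begin{proposition}\label{p:open}
The set $\cT$ is open, and $T_*$ is continuous on it.
\end{proposition}

\begin{proof}
Consider a solution with data in $\cT$. Denote its Taylor coefficient by $\bar a$ and its vanishing time by $\bar T$. By compactness, there are $K_0,c_0>0$ such that
\[
D_t\bar a\le K_0\bar a-3c_0
\]
on the whole surface, for all times close to $\bar T$.

Let $t_1<\bar T$ be such a time, to be chosen at the end. By Theorem \ref{t:iptt}, nearby smooth data have smooth solutions with $a>0$ on $[0,t_1]$. By shrinking the neighborhood of the data, we can make them as close as we wish to the reference solution at time $t_1$, in any fixed $C^m$ norm. In particular, we may assume that $D_ta\le K_0a-2c_0$ at time $t_1$, and that any fixed number of derivatives of the state at time $t_1$ is bounded independently of $t_1$.

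\emph{Step 1: bounds which are uniform as $a\to0$.} Restart the flow map at time $t_1$. Let $M$ be a large constant depending only on the reference solution. We make the bootstrap assumption that on an interval $[t_1,t_2]$, with $t_2-t_1\le\tau_0$, the solution is smooth, has $a>0$, and satisfies
\begin{equation}\label{boot}
\text{its $C^{2,1/2}$ size is at most }M,\qquad D_ta\le K_0a-c_0 .
\end{equation}
If $\tau_0$ is small in terms of $M$, the surface is covered by finitely many charts satisfying \eqref{small}. In each of them, \eqref{trans} holds with $K=K_0+2L+1$.

Apply Proposition \ref{p:cross}a), and then \eqref{trace} with $t'=t_1$. For each $m$, this bounds $\Gamma_t$ and the trace of $v(t)$ in $C^m$. The bound depends only on $M$, $K_0$, $c_0$ and finitely many derivatives of the state at time $t_1$.

The interior is controlled by the vorticity. Elliptic regularity for $\Delta v^i=\partial_j\omega_{ij}$ gives
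\[
\|v\|_{H^m(\Omega_t)}\lesssim1+\|\omega\|_{H^{m-1}(\Omega_t)}.
\]
The equation $D_t\omega=-(\nabla v)^T\omega-\omega\nabla v$ and the Gagliardo--Nirenberg inequalities give
\[
\frac d{dt}\|\omega\|_{H^{m-1}(\Omega_t)}^2\lesssim\|v\|_{W^{1,\infty}(\Omega_t)}\|v\|^2_{H^m(\Omega_t)}.
\]
By Gr\"onwall's inequality and \eqref{pressure}, all spatial derivatives of $v$ and $p$ are bounded on $[t_1,t_2]$. These bounds do not involve $\min a$.

\emph{Step 2: closing the bootstrap.} Using Step 1 for one fixed $m$, we find that $X_{tt}=-(\nabla p)\circ X$ is bounded in $C^{2,1/2}$, independently of $t_1$. By Lemma \ref{l:schauder}, $D_ta$ and $D_t^2a$ are also bounded. Hence the quantities in \eqref{boot} differ from their values at time $t_1$ by $O(\tau_0)$. This improves \eqref{boot} for some $\tau_0>0$ independent of $t_1$.

By Theorem \ref{t:iptt}(iii), the solution therefore continues, with \eqref{boot}, until either $t=t_1+\tau_0$ or $\min a$ tends to zero. By Step 1 and the equations, it extends smoothly to the endpoint.

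\emph{Step 3: the coefficient vanishes.} Since $\bar a$ has a zero at time $\bar T$, we may assume that $\min a(t_1)\le C(\bar T-t_1)$. Along the corresponding particle, \eqref{boot} shows that $a$ cannot stay positive for longer than $C'(\bar T-t_1)$, provided $\bar T-t_1$ is small. Choose $t_1$ so that this time is less than $\tau_0$.

The solution then reaches a first time $T_*$ at which $a$ has a zero. At every such zero, $D_ta\le-c_0$ by \eqref{boot}. So the data belong to $\cT$, and $|T_*-\bar T|\lesssim\bar T-t_1$. Since $t_1$ can be arbitrarily close to $\bar T$, this also proves continuity.
\end{proof}

\subsection{Generic inextendibility}
For $N\ge2$ and rational $T>0$, let $\cS_{N,T}$ be the set of smooth states which have a $C^{2,1/N}$ solution on $[0,T]$ of size at most $N$. As in the proof of Theorem \ref{t:non}, this set is closed. By Proposition \ref{p:open}, the set
\[
\cT_T=\{u\in\cT:T_*(u)<T\}
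\]
is open. Every datum in $\cT$ whose solution extends beyond $T_*$ lies in one of the countably many sets $\cS_{N,T}\cap\cT_T$. The following proposition therefore completes the proof of Theorem \ref{t:break}.

\begin{proposition}
The set $\cS_{N,T}\cap\cT_T$ has empty interior.
\end{proposition}

\begin{proof}
Suppose that $u$ is an interior point. Then for some $k$, all smooth states sufficiently close to $u$ in $C^k$ belong to $\cS_{N,T}$. Let $T_0=T_*(u)$. Choose a particle of the solution of $u$ at which $a(T_0)=0$, and write $D_ta(T_0)=-2c_0$ there. Set
\[
t_1=T_0-\tau,\qquad t_2=T_0+\tau,
\]
where $\tau>0$ is small in terms of $u$, $N$, $T$ and $c_0$.

Let $(\bar v,\partial\bar\Omega)$ be the smooth state reached at time $t_1$. After a rigid motion, the chosen particle is at the origin at that time, and a map $\bar X$ of the form \eqref{chart} parametrizes $\bar\Omega$ near it.

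We extend $\bar v$ to a smooth divergence free field on a neighborhood of the closure of $\bar\Omega$. To do so, take any smooth extension and remove its divergence by integrating along the outer normal lines.

\emph{Step 1: a traveling wave packet.} Fix an integer $r$ which is large in terms of $k$ and $d$. Let $\mathcal G$ be the fundamental solution of the Laplacian, and set
\[
\Psi(x)=\partial_1^2\mathcal G(x+e_d),\qquad\xi(x)=\lambda^{\frac d2-r-1}(\nabla\Psi)(\lambda x),\qquad\eta=\lambda^{-\frac12}\partial_1\xi .
\]
For large dyadic $\lambda$, the pole $-e_d/\lambda$ is at distance at least $1/(2\lambda)$ from $\bar\Omega$. On the $1/(4\lambda)$ neighborhood of $\bar\Omega$, the fields $\xi$ and $\eta$ are smooth, divergence free and curl free. There they satisfy
\begin{equation}\label{packet}
\|\xi\|_{H^j}\lesssim\lambda^{j-r-1},\qquad\|\eta\|_{H^j}\lesssim\lambda^{j-r-\frac12},\qquad j\ge0 .
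\end{equation}

Let $\Phi$ be the time one flow of $\xi$. It preserves volume. After rescaling by $\lambda$, it becomes the time one flow of $\lambda^{\frac d2-r}\nabla\Psi$. Hence $\Phi-\mathrm{id}-\xi$ satisfies the first bound in \eqref{packet} with an extra factor $\lambda^{\frac d2-r}$.

Define a smooth state at time $t_1$ by
\[
\Omega^\lambda=\Phi(\bar\Omega),\qquad v^\lambda=\bar v+\eta .
\]
As $\lambda\to\infty$, it converges to $(\bar v,\partial\bar\Omega)$ in $C^m$ for every $m<r-\frac d2$.

Solve backward to time zero using Theorem \ref{t:iptt}. By the choice of $r$, the resulting smooth data converge to $u$ in $C^k$. For large $\lambda$ they belong to $\cS_{N,T}$. By uniqueness, their $C^{2,1/N}$ solutions pass through $(v^\lambda,\partial\Omega^\lambda)$ at time $t_1$. These solutions continue to time $t_2<T$, with bounds independent of $\lambda$.

\emph{Step 2: the upper bound.} For these solutions we take $t_1$ as the initial time and use the chart with $X(t_1)=\Phi\circ\bar X$. We choose $\tau$ small, then $\rho$ small, and then let $\lambda$ be large. Condition \eqref{small} holds on $[t_1,t_2]$, since $\nabla_xv$ is bounded in terms of $N$ and $u$.

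At time $t_1$, the functions $a$ and $D_ta$ converge to those of the solution of $u$. By Lemma \ref{l:schauder}, $D_t^2a$ is bounded independently of $\lambda$ and $\tau$. Thus, throughout the chart,
\[
D_ta=-2c_0+O(\tau),\qquad a=-2c_0(t-T_0)+O(\tau^2).
\]
For small $\tau$, this gives \eqref{trans} with $K=2L+1$. It also gives $a\le-c_0\tau/2$ on $[T_0+\tau/2,t_2]$.

Next we check \eqref{data}. By \eqref{packet}, $X(t_1)$ is bounded in $H^{r+1}$, and
\[
X_t(t_1)=(\bar v+\eta)\circ X(t_1)
\]
is bounded in $H^{r+\frac12}$. Since $\eta$ is curl free, $\omega_0$ is the pullback by $X(t_1)$ of the fixed smooth vorticity of $\bar v$. So it is bounded in $H^r$. Hence \eqref{data} holds uniformly in $\lambda$.

Take $\chi=1$ near the origin. Proposition \ref{p:cross}b), applied at the frequency $\lambda$ of the packet, gives
\begin{equation}\label{upper}
\left|\int\zeta_t(t_1)\cdot\partial_1\zeta(t_1)\,dy\right|\lesssim\lambda^{-2r-\frac34}.
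\end{equation}

\emph{Step 3: the lower bound.} The map $\bar X$ is smooth, and $\bar v\circ X(t_1)$ is bounded in $H^{r+1}$. Therefore, in $L^2(B_\rho^+)$,
\[
\partial_1\zeta(t_1)=\partial_1\delta(\xi\circ\bar X)+o(\lambda^{-r}),\qquad\zeta_t(t_1)=\delta(\eta\circ\bar X)+o(\lambda^{-r-\frac12}).
\]
Change variables to $z=\lambda y$. Then $\lambda\bar X(z/\lambda)\to z$, and $P_\lambda$ becomes a fixed multiplier $P$ supported on an annulus. Since $|\nabla^j\Psi(x)|\lesssim|x+e_d|^{-d-j}$, dominated convergence gives
\[
\lambda^{2r+\frac12}\int\zeta_t(t_1)\cdot\partial_1\zeta(t_1)\,dy\longrightarrow\int_{z_d>0}|P\,\partial_1\nabla\Psi|^2\,dz .
\]
The Fourier transform of $\Psi$ in $z'$, with dual variable $\nu$, is a nonzero multiple of $\nu_1^2|\nu|^{-1}e^{-|\nu|(z_d+1)}$. So the limit is positive. This contradicts \eqref{upper}.
\end{proof}

\section{Affine solutions}\label{s:affine}

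We recall the affine solutions of \eqref{euler}; see \cite{Sideris}. They are given by
\[
X=M(t)y,\qquad p=\tfrac\mu2(1-|y|^2),\qquad|y|<1,
\]
where $\det M=1$ and
\begin{equation}\label{affine}
\ddot M=\mu M^{-T},\qquad\mu=\frac{\tr S^2}{\tr(M^{-T}M^{-1})},\qquad S=\dot MM^{-1}.
\end{equation}
These are the geodesics of $SL(d,\R)$ in the Euclidean metric. They exist for all time, and $|\dot M|$ is constant. The Taylor coefficient is $a=\mu|M^{-T}y|$.

Since $\dot S=\mu M^{-T}M^{-1}-S^2$, we have
\begin{equation}\label{cubic}
\frac d{dt}\tr S^2=-2\tr S^3\qquad\text{whenever }\mu=0 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{c:ell}]
Let $d\ge3$. Take $M=I$ at some time, and let $S$ at that time permute the first three coordinates cyclically and annihilate the others. Then $\tr S=\tr S^2=0$ and $\tr S^3=3$. By \eqref{cubic}, $\mu$ decreases transversally through zero. The state at a slightly earlier time belongs to $\cT$.

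Now let $d=3$, and consider a Dirichlet ellipsoid. It suffices to approximate its initial state by elements of $\cT$. Indeed, by Theorem \ref{t:break} and Baire's theorem, the data which break down are dense in $\cT$.

At least one diagonal entry of $\dot M(0)$ is positive, say the third. Consider solutions of the form $M=\diag(B,c)$, where
\[
B=\begin{pmatrix}\operatorname{Re}z+b&-\operatorname{Im}z\\ \operatorname{Im}z&\operatorname{Re}z-b\end{pmatrix},\qquad z\in\mathbb C,\quad b\in\R .
\]
Then $D:=\det B=|z|^2-b^2=1/c$, and \eqref{affine} becomes
\[
\ddot z=\mu cz,\qquad\ddot b=-\mu cb,\qquad\ddot c=\mu/c .
\]
In particular, $j=\operatorname{Im}(\bar z\dot z)$ is conserved.

The Dirichlet ellipsoid has $z$ real and positive. We perturb it by adding $i\epsilon$ to $\dot z(0)$, with $\epsilon\neq0$ small. This keeps $\tr S(0)=0$, $\mu(0)>0$ and $\dot c(0)>0$, and it makes $j\ne0$.

We claim that $\mu$ vanishes at some positive time. Otherwise $c$ is convex, so $c\approx t$ for large $t$. Since $|\dot M|$ is constant, we then have
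\[
|z|+|b|=O(t),\qquad\dot b,\ \dot c=O(1),\qquad D=O(t^{-1}),\qquad\dot D=O(t^{-2}).
\]
Using $\det\dot B=|\dot z|^2-\dot b^2$ and $\operatorname{Re}(\bar z\dot z)=b\dot b+\frac12\dot D$, we find
\[
|z|^2\det\dot B=j^2+b\dot b\dot D+\tfrac14\dot D^2-D\dot b^2=j^2+O(t^{-1}).
\]
So $\det\dot B\gtrsim t^{-2}$ for large $t$. On the other hand,
\[
\tr S^2=2\,\dot c^2/c^2-2c\det\dot B .
\]
The first term is $O(t^{-2})$, while $c\det\dot B\gtrsim t^{-1}$. Hence $\mu<0$ for large $t$, a contradiction.

Let $T_*$ be the first zero of $\mu$. Suppose that $\dot\mu(T_*)=0$. By \eqref{cubic}, the $3\times3$ matrix $S(T_*)$ satisfies $\tr S=\tr S^2=\tr S^3=0$, so it is nilpotent. The straight line
\[
t\mapsto\big(I+(t-T_*)S(T_*)\big)M(T_*)
\]
then lies in $SL(3,\R)$ and is a geodesic. By uniqueness it coincides with $M$, which gives $\mu\equiv0$. This contradicts $\mu(0)>0$.

Therefore $\dot\mu(T_*)<0$, and the perturbed state belongs to $\cT$. Letting $\epsilon\to0$ completes the proof.
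\end{proof}

\end{document}
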